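# An Integrable Shallow Water Equation Justified Beyond the Korteweg–de Vries Time Scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dullin, Gottwald and Holm formally derived an integrable equation that describes shallow water waves one order more accurately than the Korteweg–de Vries (KdV) equation. For waves of amplitude $\epsilon$, its extra terms become visible at times $t\sim\epsilon^{-2}$, whereas existing approximation theorems stop at the KdV time $t\sim\epsilon^{-1}$. We reach the longer time scale for periodic waves. Every smooth long-wave datum launches a solution of the free-surface Euler equations that stays smooth for $t\le T_0\epsilon^{-2}$, with $T_0$ arbitrary and $\epsilon$ small. Two counterpropagating solutions of the integrable equation approximate it with error $O((\epsilon+\epsilon^2t)^2)$, the square of the KdV error. For generic data the error tends to zero on the whole interval, and for Diophantine finite-gap data it is $O(\epsilon^2+\epsilon^3t)$.

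---

Long gravity waves of small amplitude obey the KdV equation at leading order. Dullin, Gottwald and Holm [1] showed by formal asymptotics that the next order is governed by another integrable equation, the Camassa–Holm equation [2] with linear dispersion:

$$
m_t+u_x+\frac\epsilon2(um_x+2mu_x)+\frac\epsilon6(1-6\nu)u_{xxx}=0,\qquad m=u-\epsilon\nu u_{xx}. \tag{1}
$$

Here $\epsilon$ is both the ratio of amplitude to depth and the squared ratio of depth to wavelength. We fix their optimal value $\nu=19/60$. The elevation is recovered from $u$ by a nonlocal transformation of Kodama [3]. KdV dynamics takes place on times $t\sim\epsilon^{-1}$, but the terms that distinguish (1) from KdV need $t\sim\epsilon^{-2}$ to have an effect of order one.

The rigorous theory has not reached that time. KdV is justified for $t\lesssim\epsilon^{-1}$ [4,5]. Constantin and Lannes [6] justified Camassa–Holm equations for larger waves, again up to the inverse of the amplitude. Wright [7] and Bambusi [8] proved second-order approximations on the line, with error $O(\epsilon^2)$ for $t\lesssim\epsilon^{-1}$. The longer time scale is posed as an open problem in [8] and in [9], which also treats the periodic normal form. Logarithmic extensions of the KdV time are known for lattice and Boussinesq models [10].

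Even the existence of the Euler solution is an issue. The cubic lifespan of [11] reduces to $t\sim\epsilon^{-1}$ in the present scaling, and [12] observes that known lifespans of order $\epsilon^{-2}$ do not track the shallowness parameter.

We prove two results for periodic waves: the Euler solution exists on the time scale $\epsilon^{-2}$, and (1) describes it there.

Let the irrotational fluid occupy $0<Y<1+\epsilon\eta(x,t)$, with $x\in\mathbb R/2\pi\mathbb Z$ and no surface tension. The scaled potential satisfies $\epsilon\phi_{xx}+\phi_{YY}=0$, with $\phi_Y=0$ on the bottom. Let $w$ be the $x$-derivative of its surface value. The Euler equations are [5]

$$
\eta_t=-\partial_x\int_0^{1+\epsilon\eta}\phi_x\,dY,\qquad
w_t=-\partial_x\Big(\eta+\frac\epsilon2w^2-\frac{\epsilon^2(\eta_t+\epsilon\eta_xw)^2}{2(1+\epsilon^3\eta_x^2)}\Big). \tag{2}
$$

Write $\langle f\rangle$ for the mean, $\Pi f=f-\langle f\rangle$, $\partial^{-1}f$ for the zero-mean primitive of $\Pi f$, and $\|\cdot\|_s$ for the $H^s$ norm. The choice of depth and frame gives $\langle\eta\rangle=\langle w\rangle=0$. For each direction $\sigma=\pm$ put $a_\sigma=(\eta+\sigma w)/2$.

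**Theorem 1.** *Let the data range over a bounded set of zero-mean $C^\infty$ functions. For all $T_0$ and $s$ there are $\epsilon_0,C>0$ such that, for $\epsilon\le\epsilon_0$, the solution of (2) exists on $0\le t\le T_0\epsilon^{-2}$ and satisfies $\|a(t)\|_s\le C$. The same holds for (1).*

Given zero-mean solutions $u^\pm$ of (1), define

$$
U_\sigma(x,t)=u^\sigma(x-\sigma\epsilon^2\kappa_\sigma t,\ \sigma t),\qquad \kappa_\sigma=-\tfrac{29}{40}e_\sigma-\tfrac14e_{-\sigma},
$$

where $e_\sigma=\langle(u^\sigma)^2+\epsilon\nu(u^\sigma_x)^2\rangle$ is conserved. Define also

$$
\begin{aligned}
\Theta_\sigma(U)={}&\tfrac{17}{40}\Pi U_\sigma^2-\tfrac1{20}U_{\sigma xx}-\tfrac15(U_\sigma\partial^{-1}U_\sigma)_x\\
&+\tfrac18\Pi U_{-\sigma}^2+\tfrac1{12}U_{-\sigma xx}+\tfrac14(U_\sigma\partial^{-1}U_{-\sigma})_x .
\end{aligned}\tag{3}
$$

When $U_-=0$, the relation $a=U+\epsilon\Theta(U)$ gives $\eta=U_++\epsilon(\frac7{20}U_+^2-\frac15U_{+x}\partial^{-1}U_++\frac1{30}U_{+xx})$ up to a constant. This is the transformation of [1].

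A pair $\varphi=(\varphi_+,\varphi_-)$ of smooth zero-mean functions has KdV actions $I_{\sigma n}$ and frequencies $\varpi_{\sigma n}$, $n\ge1$, recalled below. Call a nonzero, finitely supported integer vector $(j_{\sigma n})$ *admissible* if it vanishes wherever $I_{\sigma n}=0$ and $\sum_n nj_{\sigma n}=0$ for each $\sigma$. We call $\varphi$ *nonresonant* if $j\cdot\varpi\ne0$ for all admissible $j$. We call it *Diophantine* if only finitely many actions are nonzero and $|j\cdot\varpi|\ge c|j|^{-p}$ for some $c,p>0$ and all admissible $j$.

**Theorem 2.** *Fix $\varphi$, $T_0$ and $s$. Suppose that, in every Sobolev norm,*

$$
U(0)=\varphi+O(\epsilon),\qquad a(0)=U(0)+\epsilon\Theta(U(0))+O(\epsilon^2).
$$

*Put $\operatorname{err}(t)=\|a-U-\epsilon\Theta(U)\|_s$. For small $\epsilon$ and $0\le t\le T_0\epsilon^{-2}$:*

*(a) $\operatorname{err}(t)\le C(\epsilon+\epsilon^2t)^2$;*

*(b) if $\varphi$ is nonresonant, then $\sup_t\operatorname{err}(t)\to0$ as $\epsilon\to0$;*

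*(c) if $\varphi$ is Diophantine, then $\operatorname{err}(t)\le C(\epsilon^2+\epsilon^3t)$.*

Any fixed Euler datum $a(0)=\varphi$ is covered, by taking $U(0)=\varphi-\epsilon\Theta(\varphi)$.

The proof uses several known ideas: modified energies [11,13], conformal variables [11,14], the Hamiltonian and Kodama normal forms [1,3,8,9,15], and averaging in KdV action-angle variables [16]. The main new step is an energy for the Euler equations that grows at rate $\epsilon^2$ at all frequencies. The usual cubic correction is not small for long waves, because they are nearly resonant. We therefore start from a conserved quantity of KdV and correct only what remains.

*The KdV integrals yield an energy that grows at rate $\epsilon^2$.* We prove this for a class of systems containing both (1) and (2). Put $\delta=\sqrt\epsilon$ and $D=-i\partial_x$. All constants are independent of $\epsilon$. Write $\lambda\in S^d$ if $|\lambda^{(j)}(k)|\lesssim(1+|k|)^{d-j}$ for all $j$. Let $\omega$ be either of the dispersion relations

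$$
\omega(k)=k\Big(\frac{\tanh\delta k}{\delta k}\Big)^{1/2},\qquad \omega(k)=\frac{9k}{19}+\frac{10k}{19(1+\nu\epsilon k^2)}. \tag{4}
$$

Both are odd and increasing, and satisfy

$$
|\omega^{(j)}|\lesssim|\omega||k|^{-j},\qquad \frac{\omega-k}\epsilon\in S^3,\qquad \frac{\omega-k+\epsilon k^3/6}{\epsilon^2}\in S^5. \tag{5}
$$

Let $z=(z_+,z_-)$ be real, smooth and of zero mean, with $\|z\|_{s_0}\le C_*$ for a large absolute integer $s_0$. Constants may depend on $C_*$ and on the Sobolev index. Call $g$ *tame of order $d$* if $\|g\|_s\lesssim1+\|z\|_{s+d}$ for $s\ge0$.

Exponents written $O(1)$ are absolute. A bilinear multiplier has *order $d$* if

$$
|B(k,\ell)|+|k|\,|B(k+1,\ell)-B(k,\ell)|\lesssim|k|^d|\ell|^{O(1)}\quad\text{for }|k|\ge|\ell|\ge1,
$$

and likewise with the two frequencies exchanged. Consider

$$
\partial_tz_\sigma=-\sigma i\omega(D)z_\sigma+\epsilon Q_\sigma+\epsilon^2\Pi(P'_\sigma z_\sigma+R_\sigma),\qquad Q_\sigma=\Pi\big(P_\sigma z_\sigma+B_\sigma(z,z)\big), \tag{6}
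$$

under the following hypotheses.

- **(H1)** $R$ is tame of order $0$. The operators $P_\sigma,P'_\sigma$ are finite sums of terms $f_\sigma\,i\lambda(D)$, with $f_\sigma$ tame of order $0$ and $\lambda\in S^1$ odd. In each term, either $f_+=f_-$ or $|\lambda|\lesssim|\omega|$.
- **(H2)** In $P_\sigma$, each $f_\sigma$ is a linear combination of terms $\mu(D)z_\pm$ with $\mu\in S^0$. The symbols $\mu,\lambda$ differ from their values at $\epsilon=0$ by elements of $\epsilon S^2,\epsilon S^3$, respectively. At $\epsilon=0$, $P_\sigma=\sigma(-\frac32z_\sigma+\beta z_{-\sigma})\partial_x$ for a constant $\beta$.
- **(H3)** $B$ has order $0$, and $B/\epsilon$ has order $2$.

A single equation for $z_+$ is also allowed; then all terms involving $z_-$ are absent.

**Proposition.** *For each integer $N\ge s_0$ and small $\epsilon$, solutions of (6) satisfy $\|z(t)\|_N\le Ce^{C\epsilon^2t}(1+\|z(0)\|_N)$ as long as $\|z\|_{s_0}\le C_*$.*

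We need two lemmas. A *form* of degree $n\ge2$ is a sum

$$
F(z)=\sum_{\sigma_j}\ \sum_{k_1+\dots+k_n=0}F^{\sigma_1\dots\sigma_n}(k_1,\dots,k_n)\prod_j\hat z_{\sigma_j}(k_j)
$$

over nonzero frequencies, with symmetric symbol. Let $K$ be the largest and $L$ the third largest of the $|k_j|$, with $L=1$ if $n=2$. Let $\Delta$ be the increment of the symbol when the two largest frequencies are shifted by $+1$ and $-1$. The form has *order $r$* if

$$
|F|+K|\Delta F|\lesssim K^rL^{O(1)}.
$$

The bound on $\Delta F$ needs checking only for $K\gg L$. The *mixed part* of $F$ consists of the terms whose two largest frequencies have opposite directions. We write $\mathcal O$ for any quantity bounded by $C(1+\|z\|_N^2)$.

**Lemma 1.** *Let $F$ have order $r$, and let $d\le5$. Then $dF(z)[g]=\mathcal O$ in each of these cases:*

*(i) $g$ is tame of order $d$, and $r+d\le2N$.*

*(ii) $g_\sigma=\Pi(f_\sigma\,i\lambda(D)z_\sigma)$, with $f_\sigma$ tame of order $0$, $\lambda\in S^d$ odd, $d\ge1$ and $r+d-1\le2N$. In addition, either $f_+=f_-$, or the mixed part satisfies $|\lambda(k)F|\lesssim K^{2N}L^{O(1)}$ for $|k|\le2K$.*

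*Proof.* The two largest frequencies are comparable. By Young's inequality, a sum with symbol $O(K^{s+s'}L^{O(1)})$ is bounded by the $H^s$ and $H^{s'}$ norms of the corresponding two factors, times fixed low norms of the others. This proves (i).

For (ii), we may raise $r$ to $2N+1-d$. The derivative is a sum with symbol

$$
F(k_1+p,k_2,\dots)\,\hat f_{\sigma_1}(p)\,\lambda(k_1).
$$

Define $K,L$ using $p,k_1,\dots,k_n$. It suffices to bound the coefficient of $\hat f(p)$ by $K^{2N}L^{O(1)}$. This is immediate if $K\lesssim L$, or if $k_1$ is not one of the two largest frequencies. If these are $k_1$ and $p$, all arguments of $F$ are $O(L)$, and $L^rK^d\le K^{2N}L$.

In the remaining case the two largest are $k_1$ and, say, $k_2$. Symmetrization gives

$$
F(k_1+p,k_2,\dots)\hat f_{\sigma_1}(p)\lambda(k_1)+F(k_1,k_2+p,\dots)\hat f_{\sigma_2}(p)\lambda(k_2).
$$

The two values of $F$ differ by $O(K^{r-1}L^{O(1)})$, and $\lambda(k_1)+\lambda(k_2)=O(K^{d-1}L)$ by oddness. This suffices when $f_{\sigma_1}=f_{\sigma_2}$. Otherwise the assumption on the mixed part applies. ∎

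**Lemma 2.** *Let $k_1+k_2+k_3=0$ with $|k_1|\ge|k_2|\ge|k_3|\ge1$. Put $\Omega=\sum\sigma_j\omega(k_j)$ and $\theta=\min(1,\epsilon K^2)$. Then*

$$
|\Omega|\gtrsim\begin{cases}\theta/L,&\sigma_1=\sigma_2=\sigma_3,\\ 1,&\sigma_1=\sigma_2\ne\sigma_3,\\ \omega(K),&\sigma_1\ne\sigma_2.\end{cases}
$$

*In every case $K|\Delta\Omega|\lesssim L^2|\Omega|$ for $K\gg L$.*

*Proof.* We may take the frequencies to be $(-K,k,L)$, with $K=k+L$. The last two lower bounds follow from monotonicity.

For the first, consider the first relation in (4). With $f=\xi\tanh\xi$,

$$
2ff''-f'^2=-(\tanh\xi-\xi\operatorname{sech}^2\xi)^2-4\xi^2\tanh^2\xi\operatorname{sech}^2\xi .
$$

Hence $(\sqrt f)''<0$ for $\xi>0$, and $(\sqrt f)''\sim-\xi$ near zero. It follows that

$$
|\Omega|\ge\int_0^1\big(\omega'(s)-\omega'(k+s)\big)ds\gtrsim\theta .
$$

For the second relation in (4), with $\epsilon'=\nu\epsilon$,

$$
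|\Omega|=\frac{10}{19}\,\frac{\epsilon'kLK\,\big(3+\epsilon'(k^2+kL+L^2)\big)}{(1+\epsilon'k^2)(1+\epsilon'L^2)(1+\epsilon'K^2)}\gtrsim\frac\theta L .
$$

Finally, (5) gives $|\Delta\Omega|\lesssim L\min(K^{-1},\epsilon K)=L\theta/K$ if $\sigma_1=\sigma_2$, and $|\Delta\Omega|\lesssim\omega(K)/K$ otherwise. ∎

*Proof of the Proposition.* Put $\mathcal K_3(u)=\frac32uu_x+\frac16u_{xxx}$. The KdV equation $u_t+\mathcal K_3(u)=0$ has conserved quantities [17,19]

$$
E_N(u)=\int(\partial^Nu)^2dx+\sum_{n=3}^{N+2}E^{(n)}(u).
$$

Here $E^{(n)}$ is the integral of a differential polynomial of degree $n$ with $2N+4-2n$ derivatives, so it is a form of that order. Let $E=E_N(z_+)+E_N(z_-)$, with homogeneous parts $E^{(n)}$, $n\ge2$. It has no mixed part.

*Step 1: the derivative of $E$.* By (5), (H2) and (H3), the right side of (6) equals

$$
-\sigma\big(z_{\sigma x}+\epsilon\mathcal K_3(z_\sigma)\big)+\epsilon\mathcal Y_\sigma+\epsilon^2\big(\sigma i\lambda_5(D)z_\sigma+Q'_\sigma+\Pi(P'_\sigma z_\sigma+R_\sigma)\big).
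$$

Here $\mathcal Y_\sigma=\sigma\beta\Pi(z_{-\sigma}z_{\sigma x})$, and $\lambda_5\in S^5$ is odd. The quadratic term $Q'$ is a sum of bilinear terms that are tame of order $2$ and of terms as in Lemma 1(ii) with $d=3$.

The first term conserves $E$, and $\lambda_5$ contributes nothing to the derivative of $E^{(2)}$. Lemma 1 bounds the effect of $P'z+R$ on all of $E$, of $Q'$ on degrees $n\ge3$, and of $\lambda_5$ on degrees $n\ge4$. Thus

$$
\dot E=\epsilon\,\mathcal T+\epsilon\,dE^{(\ge3)}[\mathcal Y]+\epsilon^2\mathcal O. \tag{7}
$$

The cubic form $\mathcal T$ has two expressions, equal because KdV conserves $E$:

$$
\begin{aligned}
\mathcal T&=dE^{(2)}[Q]-dE^{(3)}\big[\sigma i\epsilon^{-1}(\omega(D)-D)z\big]\\
&=dE^{(2)}[\mathcal Y]+\epsilon\big(dE^{(2)}[Q']+dE^{(3)}[\sigma i\lambda_5(D)z]\big).
\end{aligned}\tag{8}
$$

*Step 2: removing $\mathcal T$.* For $\mu\in S^{d'}$ and odd $\lambda\in S^d$, the form $dE^{(2)}[\mu(D)z_\pm\cdot i\lambda(D)z_\sigma]$ has order $2N+\max(d',d-1)$. Indeed, its symbol is a multiple of $k_2^{2N}\mu(p)\lambda(k_1)$, and there are three cases:

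- If $p$ is the smallest frequency, symmetrization produces $k_2^{2N}\lambda(k_1)+k_1^{2N}\lambda(k_2)$. This vanishes at $k_2=-k_1$, which gains one order.
- If $k_1$ is the smallest, the order is $2N+d'$.
- If $k_2$ is the smallest, the symbol is $O(L^{2N}K^{O(1)})=O(K^{2N-1}L^{O(1)})$.

The last two arguments also show that $dE^{(2)}[B]$ has order $2N+d$ if $B$ has order $d$. Further, $dE^{(3)}[\sigma i\lambda(D)z]$ has order $2N+d-3$, because $\sum\lambda(k_j)$ has order $d-1$.

So the first line of (8) shows that $\mathcal T$ has order $2N$. On terms with three equal directions $dE^{(2)}[\mathcal Y]$ vanishes, and the second line shows that $\mathcal T/\epsilon$ has order $2N+2$. On those terms, therefore,

$$
|\mathcal T|+K|\Delta\mathcal T|\lesssim\theta K^{2N}L^{O(1)} .
$$

The factor $\theta$ cancels the small divisor in Lemma 2. Hence the form $\mathcal C$ with symbol $\mathcal T/(i\Omega)$ has order $2N$, and its mixed part is $O(K^{2N}L^{O(1)}/\omega(K))$. Its derivative along the linear part of (6) is $-\mathcal T$. Lemma 1 and (H1) give

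$$
\dot{\mathcal C}=-\mathcal T+\epsilon\mathcal O. \tag{9}
$$

*Step 3: removing the coupling.* Let $g_\sigma=\delta E^{(\ge3)}/\delta z_\sigma$. By translation invariance, $g_\sigma z_{\sigma x}=\partial_x\Psi_\sigma$ for a differential polynomial $\Psi_\sigma$ in $z_\sigma$ with at most $2N-2$ derivatives per term. Put

$$
G_\sigma=\int\Psi_\sigma z_{-\sigma}\,dx-\langle z_+z_-\rangle\int g_\sigma\,dx .
$$

Along the free flow $\partial_tz_\pm=\mp\partial_xz_\pm$, its derivative is $-2\sigma\int g_\sigma\Pi(z_{-\sigma}z_{\sigma x})dx$.

Both integrals in $G_\sigma$ have order $2N-2$, and the second has no mixed part. The first equals $-\int g_\sigma z_{\sigma x}\partial^{-1}z_{-\sigma}dx$. In its mixed part $z_{-\sigma}$ carries a largest frequency. The other lies in $g_\sigma$ or in $z_{\sigma x}$, giving the bounds $K^{2N-3}L$ and $L^{2N-2}\le K^{2N-3}L$, respectively.

Equation (6) differs from the free flow by $\epsilon$ times an odd multiplier in $S^3$ and $\epsilon$ times a tame term of order $1$. Lemma 1 therefore gives, for $G=\frac\beta2(G_++G_-)$,

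$$
\dot G=-dE^{(\ge3)}[\mathcal Y]+\epsilon\mathcal O. \tag{10}
$$

*Step 4: conclusion.* By (7), (9) and (10), the energy $\mathcal E=E+\epsilon\mathcal C+\epsilon G$ satisfies $\dot{\mathcal E}=\epsilon^2\mathcal O$. Also

$$
\mathcal E=\|\partial^Nz\|_0^2+O(\|z\|_{N-1}^2)+\epsilon\mathcal O.
$$

By interpolation, $\mathcal E+C$ is comparable to $1+\|z\|_N^2$ for small $\epsilon$. Gronwall's inequality finishes the proof. ∎

*Both wave problems have the form (6).* For (1), put $\lambda=k/(1+\nu\epsilon k^2)$ and invert the Helmholtz operator:

$$
u_t+i\omega(D)u+\tfrac\epsilon2uu_x+\epsilon\,i\lambda(D)\big(\tfrac12u^2+\tfrac{\epsilon\nu}4u_x^2\big)=0 .
$$

This is the scalar case of (6), with $P'=R=0$, $P=-\frac12u\partial_x-u\,i\lambda(D)$ and

$$
B(k,\ell)=\tfrac i2\big(\lambda(k)+\lambda(\ell)-\lambda(k+\ell)\big)+\tfrac{i\epsilon\nu}4k\ell\lambda(k+\ell).
$$

The hypotheses follow from $\lambda\in S^1$, $\epsilon k\lambda\in S^0$ and $(\lambda-k)/\epsilon\in S^3$.

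For (2), measure lengths in units of the depth. Map a strip of height $h(t)$ conformally onto the fluid by a map $Z$ that preserves the period and is real on the lower edge. Let $\alpha$ be $\delta$ times the abscissa on the upper edge. Define multipliers in $\alpha$ by

$$
T=i\tau(D),\qquad \tau(k)=\frac{\tanh h\delta k}\delta,\qquad \Lambda=\Big(\frac k\tau\Big)^{1/2},\qquad S=\operatorname{sech}^2h\delta k,\qquad \omega_h=\frac k\Lambda .
$$

We let $T^{-1}$ annihilate constants. The periodic holomorphic functions that are real on the lower edge form a real algebra $\mathcal A$, with traces $f+i\delta Tf$. Write

$$
r=1/Z'=1-\epsilon(q+i\delta Tq),\qquad \rho=1-\epsilon q,\qquad J=|r|^2,
$$

and let $\epsilon\mathcal V=\epsilon(v+i\delta Tv)$ be the conjugate velocity. Both $r$ and $\mathcal V$ lie in $\mathcal A$.

Let $D_t=\partial_t+\epsilon b\partial_\alpha$ be the material derivative on the surface. The kinematic condition and the constancy of the pressure read

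$$
\delta D_tZ=\epsilon\bar{\mathcal V},\qquad \epsilon\delta D_t\mathcal V=i(1-Ar),\qquad A\text{ real}. \tag{11}
$$

The functions $Z_t-i\dot hZ'$, $Z'\mathcal V_t-Z_t\mathcal V'$, $r\mathcal V$ and $\mathcal V\mathcal V'$ belong to $\mathcal A$. By (11), so do

$$
2vr-b-i\dot h/\delta\qquad\text{and}\qquad i(A-Z')+2\epsilon^2\delta v\mathcal V_\alpha .
$$

Compare real and imaginary parts, and fix the free constant in $b$ by translating $\alpha$. This gives

$$
\dot h=-2\epsilon^2\langle vTq\rangle,\qquad b=2v-2\epsilon b',\qquad A=S(\rho/J)+2\epsilon^3[T,v]v_\alpha,
$$

where $b'=vq-T^{-1}(vTq)$. Differentiating the first equation of (11) gives $D_tr=\epsilon r(b_\alpha-r\bar{\mathcal V}_\alpha)$. Taking real parts here and in the second equation of (11), we obtain

$$
D_tq+Jv_\alpha=\epsilon\rho M,\qquad D_tv+A\,Tq=0, \tag{12}
$$

with $M=2\big(vq_\alpha-\partial_\alpha T^{-1}(vTq)-\epsilon\,Tq\,Tv_\alpha\big)$. This is a real, periodic version of the system in [11].

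We next compare norms. Put $|q,v|_s=\|q\|_s+\|\Lambda v\|_s$. Up to translation, the function $\tilde\eta(\alpha)=\eta(x(\alpha))$ solves

$$
\tilde\eta=\eta(\alpha+\epsilon T^{-1}\tilde\eta),\qquad h=1+\epsilon\langle\tilde\eta\rangle .
$$

Since $T^{-1}$ and $\partial_hT^{-1}$ are uniformly bounded, for small $\epsilon$ this map preserves a ball of $H^s$ and contracts in $L^2$. Moreover $Z'=x_\alpha+i\epsilon\delta\tilde\eta_\alpha$ and $\mathcal V=r(1+i\delta T)(x_\alpha\,w\circ x)$. So a bound on $\|a\|_{s+2}$ gives a uniform bound on $|q,v|_s$.

Conversely, $|q,v|_s$ controls $\|a\|_s$, by the formulas

$$
x_\alpha=\rho/J,\qquad 1+\epsilon\tilde\eta=\Lambda^{-2}x_\alpha,\qquad w\circ x=v-\epsilon^2Tq\,Tv/\rho .
$$

The constraints $\langle x_\alpha\rangle=1$ and $\langle\eta\rangle=\langle w\rangle=0$ give $\langle q\rangle,\langle v\rangle=O(\epsilon)$ and $h=1+O(\epsilon^2)$.

To diagonalize (12), set

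$$
\gamma=\sqrt{A/J},\quad c=\sqrt{AJ},\quad \tilde q=\partial^{-1}(\gamma q_\alpha),\quad \tilde v=\Pi\Lambda v,\quad z_\sigma=\tfrac12(\tilde q+\sigma\tilde v).
$$

Use $\gamma J=c$, $\gamma c=A$ and $T=\Lambda^{-2}\partial_\alpha$. Modulo constants, (12) becomes

$$
\begin{aligned}
D_t\tilde q+c\,i\omega_h\tilde v&=\epsilon\gamma\rho M-\epsilon b\langle\gamma q_\alpha\rangle+\partial^{-1}(\gamma_tq_\alpha-\gamma_\alpha q_t),\\
D_t\tilde v+c\,i\omega_h\tilde q&=-\epsilon[\Lambda,b]v_\alpha-[\Lambda,A]Tq+c[\Lambda^{-1}\Pi,\gamma]q_\alpha+\dot h(\partial_h\Lambda)v .
\end{aligned}\tag{13}
$$

The right sides lose no derivatives. To see this, we use the elementary facts

$$
|\partial_k^j\Lambda|\lesssim\frac{\Lambda}{(1+|k|)^j},\qquad \Lambda^2\simeq1+\delta|k|,\qquad \delta\tau,\ \Lambda^2S\in S^0,\qquad \epsilon k\tau=\Lambda^2(1-S). \tag{14}
$$

For $k+\ell\ne0$, the symbols of $b'$, $\delta[T,v]v_\alpha$ and $M$ are

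$$
1-\frac{\tau(k)}{\tau(k+\ell)},\qquad \delta k\big(\tau(k)-\tau(k+\ell)\big),\qquad 2i\tau(k)\big[\Lambda^2(k)-\Lambda^2(k+\ell)+\epsilon\ell\tau(\ell)\big],
$$

where $k$ is the frequency of $q$, or of $v_\alpha$ in the second symbol. By (14) and the mean value theorem, each is bounded by a fixed power of the smaller frequency. The first is also $O(|\ell/k|)$ for $|k|\ge2|\ell|$. The same splitting of frequencies applies to the commutators, and we obtain

$$
\begin{gathered}
\|\Lambda b'\|_s+\|\Lambda\delta[T,v]v_\alpha\|_s+\|M\|_s\lesssim|q,v|_4\,|q,v|_s,\\
\|[\Lambda,f]g\|_s\lesssim\|\Lambda f\|_s\|g\|_4+\|f\|_4\|\Lambda g\|_{s-1},\\
\|[\Lambda^{-1}\Pi,f]g\|_s\lesssim\|f\|_s\|g\|_4+\|f\|_4\|g\|_{s-1}.
\end{gathered}\tag{15}
$$

The $h$-derivatives of these operators obey the same bounds. Also $\|\Lambda Tq\|_{s-1}\lesssim\|q\|_s$.

Moser's inequalities now give the following expansions, with tame remainders in $H^s$:

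$$
\begin{gathered}
\Lambda(b-2v)=O(\epsilon),\qquad \Lambda(A-1-\epsilon Sq)=O(\epsilon^2),\\
\gamma=1+\epsilon(\tfrac12S+1)q+O(\epsilon^2),\qquad c=1+\epsilon(\tfrac12S-1)q+O(\epsilon^2),\\
q=z_++z_-+O(\epsilon),\qquad \Lambda v=z_+-z_-+O(\epsilon).
\end{gathered}
$$

In particular $\|z\|_s$ and $|q,v|_s$ are equivalent for small $\epsilon$. By (12), we also have $q_t=-v_\alpha+O(\epsilon)$ and $\gamma_t=-\epsilon(\frac12S+1)v_\alpha+O(\epsilon^2)$ in $H^{s-1}$.

Insert these expansions in (13) and use (15). The result is (6), with $\omega=\omega_1$, a tame $R$, and

$$
P_\sigma=-2\big(\Lambda^{-1}(z_+-z_-)\big)\partial_\alpha-\sigma\big((\tfrac12S-1)(z_++z_-)\big)i\omega(D),
$$

where the multipliers are now taken at $h=1$. This satisfies (H2) with $\beta=5/2$.

The operator $P'_\sigma$ has three terms. The remainder of $b$ is the same for both directions. The remainder of $c$ multiplies $i\omega(D)$. The third has the odd symbol $(\omega_h-\omega_1)/\epsilon^2\in S^1$, which is $O(|\omega|)$. So (H1) holds.

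Finally, $B$ is the quadratic part of the right sides of (13). For $k+\ell\ne0$ it is a constant linear combination of the symbols

$$
\frac{\tau(k)[\Lambda^2(k)-\Lambda^2(k+\ell)+\epsilon\ell\tau(\ell)]}{\Lambda(\ell)},\qquad
\frac{k\ell\,[S(k)-S(\ell)]}{(k+\ell)\Lambda(\ell)},\qquad
\frac{k[\Lambda(k+\ell)-\Lambda(k)]}{\Lambda(k)\Lambda(\ell)},
$$

$$
\tau(k)[\Lambda(k+\ell)-\Lambda(k)]S(\ell),\qquad k[\Lambda^{-1}(k+\ell)-\Lambda^{-1}(k)](2+S(\ell)).
$$

Each has order $0$, by (14). This implies the bounds on $B/\epsilon$ where $\delta\max(|k|,|\ell|)\ge1$. In the remaining region, use that $\Lambda$, $S$ and $\tau/k$ are smooth even functions of $\delta k$. Each symbol is then a sum of terms $\epsilon k\ell$ times a linear function of $(k,\ell)$ times a smooth function of $(\delta k,\delta\ell)$. This proves (H3).

*The two problems reduce to the same integrable flow.* In this part we assume uniform bounds in as many Sobolev norms as needed, so finite losses of derivatives are harmless. Changes of variables are computed as formal series in $\epsilon$ and truncated, as in [8]. The new unknown is thus an explicit polynomial expression in the old one.

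The functions $\partial_x^j\phi_x$ are harmonic in the unscaled fluid domain, with surface values $\operatorname{Re}(r\partial_\alpha)^j\mathcal V$. They are uniformly bounded, by reflection in the bottom and the maximum principle. With $f=\phi_x|_{Y=0}$, Taylor's formula gives

$$
\phi_x=\sum_{j\le3}\frac{(-\epsilon Y^2)^j}{(2j)!}\partial_x^{2j}f+O(\epsilon^4),
$$

together with all derivatives. Eliminating $f$ turns (2) into a polynomial system with remainder $O(\epsilon^4)$. With $H=1+\epsilon\eta$, one has $f=w+\frac\epsilon2(H^2w_x)_x+\frac{5\epsilon^2}{24}w_{xxxx}+O(\epsilon^3)$, and so

$$
\begin{aligned}
\eta_t&=-\partial_x\big(Hw+\tfrac\epsilon3(H^3w_x)_x+\tfrac{2\epsilon^2}{15}w_{xxxx}\big)+O(\epsilon^3),\\
w_t&=-\partial_x\big(\eta+\tfrac\epsilon2w^2-\tfrac{\epsilon^2}2w_x^2\big)+O(\epsilon^3).
\end{aligned}
$$

To this order $\partial_ta_\sigma=-\frac\sigma2\partial_x\,\delta\mathcal H/\delta a_\sigma$, where $\mathcal H=\sum\langle a_\sigma^2\rangle+\epsilon(\mathcal H_1+W)+\epsilon^2\mathcal H_2$ and

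$$
\begin{gathered}
\mathcal H_1=\sum_\sigma\langle\tfrac12a_\sigma^3-\tfrac16a_{\sigma x}^2\rangle,\qquad
W=\langle\tfrac13a_{+x}a_{-x}-\tfrac12a_+^2a_--\tfrac12a_+a_-^2\rangle,\\
\mathcal H_2=\langle\tfrac1{15}w_{xx}^2-\tfrac12\eta w_x^2\rangle .
\end{gathered}
$$

The coupling $W$ is the derivative along the free flow of

$$
\chi=\langle\tfrac14a_-^2\partial^{-1}a_+-\tfrac14a_+^2\partial^{-1}a_-+\tfrac16a_{+x}a_-\rangle .
$$

The Hamiltonian vector field $X^\chi$ is the second line of (3). Its Lie transform removes $W$ and leaves the second-order term

$$
\mathcal H_2'=\mathcal H_2+d\mathcal H_1[X^\chi]+\tfrac12dW[X^\chi].
$$

The free flow is $2\pi$-periodic. A second transform, generated by $\frac1{2\pi}\int_0^{2\pi}(t-\pi)\,\mathcal H_2'\circ(\text{free flow})_t\,dt$, replaces $\mathcal H_2'$ by its average. The middle term averages to zero, because $\mathcal H_1$ is invariant and $\chi$ has zero average. The other two give

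$$
\sum_\sigma\Big\langle\tfrac1{15}a_{\sigma xx}^2-\tfrac12a_\sigma a_{\sigma x}^2-\tfrac18\big(\tfrac12\Pi a_\sigma^2+\tfrac13a_{\sigma xx}\big)^2\Big\rangle-\tfrac14\langle a_+^2\rangle\langle a_-^2\rangle .
$$

The transformed unknown $y$ therefore satisfies

$$
\sigma\partial_ty_\sigma+y_{\sigma x}+\epsilon\mathcal K_3(y_\sigma)+\epsilon^2\big(\mathcal K^{\mathbf c}(y_\sigma)-\tfrac14\langle y_{-\sigma}^2\rangle y_{\sigma x}\big)=O(\epsilon^3), \tag{16}
$$

where

$$
\mathcal K^{\mathbf c}(y)=\tfrac{19}{360}\partial_x^5y+c_1yy_{xxx}+c_2y_xy_{xx}+c_3y^2y_x+c_4\langle y^2\rangle y_x
$$

and $\mathbf c=\mathbf c_E=(\frac5{12},\frac56,-\frac3{16},\frac1{16})$.

Expanding (1), and using $\nu/6=19/360$, shows that $U$ also satisfies (16), with $\mathbf c=\mathbf c_U=(\frac{19}{60},\frac{133}{120},0,-\frac{29}{40})$.

Now replace each $y_\sigma$ by $y_\sigma+\epsilon\mathcal P(y_\sigma)$, using Kodama's transformation

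$$
\mathcal P(y)=\beta_1\Pi y^2+\beta_2y_{xx}+\beta_3(y\partial^{-1}y)_x .
$$

This adds $d\mathcal P[\mathcal K_3]-d\mathcal K_3[\mathcal P]$ to $\mathcal K^{\mathbf c}$. By direct differentiation, it adds to $\mathbf c$ the vector

$$
\beta_1\big(0,-1,-\tfrac32,\tfrac32\big)+\beta_2(0,3,0,0)-\beta_3\big(\tfrac12,\tfrac32,\tfrac94,\tfrac34\big).
$$

The values $(\frac{17}{40},-\frac1{20},-\frac15)$ in the first line of (3) take $\mathbf c_U$ to $\mathbf c_E$. As a check, the values $(\frac18,\frac1{12},0)$ take $\mathbf c_E$ to the coefficients $\frac5{12},\frac{23}{24},-\frac38$ of the elevation equation in [1].

The first three components of $\mathbf c$ can be given any values in this way. We choose those of the next flow in the KdV hierarchy,

$$
\mathcal K_5(y)=\tfrac{19}{360}\big(\partial_x^5y+15yy_{xxx}+30y_xy_{xx}+\tfrac{135}2y^2y_x\big).
$$

Carrying the expansions one order further, both $a$ and $U$ are transformed into solutions of

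$$
\sigma\partial_ty_\sigma+(1+\epsilon^2\hat\kappa_\sigma)y_{\sigma x}+\epsilon\mathcal K_3(y_\sigma)+\epsilon^2\mathcal K_5(y_\sigma)=\sigma\epsilon^3X_\sigma(y)+O(\epsilon^4). \tag{17}
$$

Here $\hat\kappa_\sigma=c_4\langle y_\sigma^2\rangle-\frac14\langle y_{-\sigma}^2\rangle$, with the same $c_4$ in both problems. Call the two transformed solutions $y^E$ and $y^U$. The first-order parts of the transformations add, so

$$
a=y^E+\epsilon\Theta^E(y^E)+O(\epsilon^2),\qquad U=y^U+\epsilon\Theta^U(y^U)+O(\epsilon^2),\qquad \Theta^E-\Theta^U=\Theta. \tag{18}
$$

The field $X$ depends on the problem but not on $\epsilon$. It is polynomial, loses finitely many derivatives and commutes with translations. Let $\iota y(x)=y(-x)$. Both problems are invariant under $(x,t)\to(-x,-t)$. All our transformations commute with $\iota$; for the Lie transforms this holds because their generators are odd under $\iota$. Hence

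$$
X(\iota y)=-\iota X(y). \tag{19}
$$

*The lifespan bound follows by continuation.* We use the standard local theory for fixed $\epsilon$. Smooth data launch a unique smooth solution, which continues while a fixed Sobolev norm stays bounded and, for (2), the depth and the Taylor coefficient stay bounded below. See [5,20] for (2), where [20] includes periodic data, and [21] for (1). Here the Taylor coefficient is $AJ^{1/2}=1+O(\epsilon)$.

*Proof of Theorem 1.* The integrals $E_0,\dots,E_{s_0+2}$ control the $H^{s_0+2}$ norm [19]. Choose $C_0$, depending only on the set of data, so that $\|a\|_{s_0+2}\le C_0$ whenever these integrals of $a_\pm$ are within $1$ of their initial values.

Suppose that $\|a\|_{s_0+2}\le2C_0$ on $[0,t_*]$, with $t_*\le T_0\epsilon^{-2}$. The Proposition and the comparison of norms bound $\|a\|_N$ on this interval for any fixed $N$, once $\epsilon$ is small. Hence (17) holds there.

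The flow defined by the left side of (17) conserves each $E_j(y_\sigma)$. These quantities therefore change by $O(\epsilon^3t)=O(\epsilon)$. Since $a=y^E+O(\epsilon)$, the same is true of $E_j(a_\sigma)$. For small $\epsilon$ this improves the assumed bound to $C_0$, so the solution continues to $T_0\epsilon^{-2}$. The argument for (1) is identical. ∎

*The error is estimated in action-angle variables.* We use the following results of Kappeler–Pöschel [17] and Kappeler–Molnar [18, Section 1].

- There is a canonical map $\Phi:y\mapsto(\zeta_n)_{n\ge1}$ which, for every $s\ge1$, is a real-analytic diffeomorphism from zero-mean $H^s$ onto the sequences with $\sum n^{2s+1}|\zeta_n|^2<\infty$.
- The actions $I_n=|\zeta_n|^2$ depend only on the periodic spectrum of the associated Hill operator. The quantity $\langle y^2\rangle$ is a constant multiple of $\sum nI_n$.
- The flows of $-y_x$, $-\mathcal K_3$ and $-\mathcal K_5$ multiply $\zeta_n$ by $e^{-int}$, $e^{-i\varpi_n(I)t}$ and $e^{-i\varpi'_n(I)t}$.
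- With $\|I\|=\sum n^3|I_n|$, the sequences $\varpi_n+n^3/6$ and $(\varpi_n'-\frac{19}{360}n^5)/n$ are analytic functions of $I$ with values in $\ell^\infty$.

In these coordinates (17) reads

$$
\dot\zeta_{\sigma n}=-i\sigma\Gamma_{\sigma n}(I)\zeta_{\sigma n}+O(\epsilon^3),\qquad \Gamma_{\sigma n}=(1+\epsilon^2\hat\kappa_\sigma)n+\epsilon\varpi_{\sigma n}+\epsilon^2\varpi'_{\sigma n}. \tag{20}
$$

*Proof of Theorem 2.* We may take $s$ large. By (18) and the assumption on the data, $y^E(0)-y^U(0)=O(\epsilon^2)$. Let $y^0$ solve (17) with zero right side and datum $y^U(0)$. Denote its coordinates by $\zeta^0$ and its constant actions by $I^0$. Let $y$ be either $y^E$ or $y^U$, and put $e(t)=\|y-y^0\|_s$. By (18), it suffices to prove the stated bounds for $e$.

All trajectories are bounded in $H^{s+1}$, so they lie in a compact subset of $H^s$. There the analytic maps we use are Lipschitz, with bounded differentials. In particular, the remainder in (20) is $O(\epsilon^3)$ in the weighted sequence norm, and

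$$
|\Gamma_{\sigma n}(I)-\Gamma_{\sigma n}(I^0)|\lesssim\epsilon n\|I-I^0\|.
$$

The frequencies are real. Subtract the equations for $\zeta$ and $\zeta^0$, and let the factor $n$ fall on the smooth sequence $\zeta^0$. This gives

$$
e(t)\lesssim\epsilon^2+\epsilon^3t+\epsilon\int_0^t\|I-I^0\|\,dt' .
$$

Next, $\dot I=\epsilon^3\mathcal F(y)+O(\epsilon^4)$, where $\mathcal F=dI[X]$. The norm of $I$ involves a fixed number of derivatives, so $\mathcal F$ is Lipschitz in $H^s$ for large $s$. Put

$$
\mathcal D(t)=\sup_{t'\le t}\Big\|\int_0^{t'}\mathcal F(y^0)\,dt''\Big\| .
$$

Then $\|I-I^0\|\lesssim\epsilon^2+\epsilon^3\mathcal D+\epsilon^3\int_0^te$. Since $\epsilon^4t\le T_0\epsilon^2$, Gronwall's inequality yields

$$
e(t)\lesssim\epsilon^2+\epsilon^3t+\epsilon^4t\,\mathcal D(t). \tag{21}
$$

The trivial bound $\mathcal D\lesssim t$ proves (a).

For (b) and (c), define

$$
f(\vartheta)=\mathcal F\big(\Phi^{-1}(e^{-i\vartheta}\Phi(\varphi))\big).
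$$

This is continuous on the compact torus of angles $\vartheta_{\sigma n}$ indexed by the nonzero actions of $\varphi$. Since $y^0(0)=\varphi+O(\epsilon)$,

$$
\mathcal F(y^0(t))=f(\vartheta(t))+O(\epsilon),\qquad \dot\vartheta_{\sigma n}=\sigma\big(n+\epsilon\varpi_{\sigma n}(\varphi)\big)+O_n(\epsilon^2),
$$

where $\dot\vartheta$ is constant in time.

The mean of $f$ is zero. Indeed, $\iota$ preserves the Hill spectrum, so it preserves the actions and maps the torus to itself. It reverses the symplectic form, and hence the rotation generated by each action. It therefore preserves Haar measure. But $\mathcal F\circ\iota=-\mathcal F$, by (19).

Write the Fourier modes of $f$ as $\exp(i\sum\sigma j_{\sigma n}\vartheta_{\sigma n})$. Translation invariance forces $\sum\sigma nj_{\sigma n}=0$. Along the trajectory, such a mode has frequency

$$
\sum nj_{\sigma n}+\epsilon\,j\cdot\varpi+O_j(\epsilon^2).
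$$

Either the first sum is a nonzero integer, or $j$ is admissible.

If $\varphi$ is nonresonant, the time integral of each mode is thus $O_j(\epsilon^{-1})$. Given $\varrho>0$, Fejér summation approximates $f$ uniformly within $\varrho$ by a finite combination of its own modes. Hence

$$
\mathcal D(t)\le C_\varrho\epsilon^{-1}+(\varrho+C\epsilon)t .
$$

By (21), $\limsup_{\epsilon\to0}\sup_te\lesssim\varrho$. This proves (b).

If $\varphi$ is Diophantine, the torus is finite-dimensional and $f$ is smooth. Split $f=f_1+f_2$, where $f_2$ contains the admissible modes. The equations

$$
\sum\sigma n\,\partial_{\vartheta_{\sigma n}}g_1=f_1,\qquad \sum\sigma\varpi_{\sigma n}\partial_{\vartheta_{\sigma n}}g_2=f_2
$$

have smooth solutions. Along the trajectory, $\frac d{dt}(g_1+\epsilon^{-1}g_2)=f+O(\epsilon)$. So $\mathcal D\lesssim\epsilon^{-1}+\epsilon t\lesssim\epsilon^{-1}$, and (21) proves (c). ∎

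*Discussion.* The hypothesis of (b) is generic. Near zero, $\varpi_n=-n^3/6+c\,I_n+\dots$ with $c\ne0$ [17,18]. Each $j\cdot\varpi$ is therefore a nonconstant analytic function of $\varphi$. By Baire's theorem the nonresonant data contain a dense $G_\delta$ subset of $C^\infty$, and the same holds among unidirectional data. A cnoidal wave, or a counterpropagating pair of them, has no admissible $j$ and satisfies (c).

KdV cannot replace (1) on this time scale. By (20), the second-order terms shift the $n$th phase by $\epsilon^2t\,(\frac{19}{360}n^5+O(n))$. An $O(\epsilon)$ change of the KdV datum, or an $O(\epsilon^2)$ change of frame, shifts it by only $O(n\epsilon^2t)$. Thus the KdV error is $O(\epsilon+\epsilon^2t)$. For nonresonant $\varphi$ with infinitely many nonzero actions, its supremum over $[0,T_0\epsilon^{-2}]$ stays bounded away from zero under all such adjustments. The value $\nu=19/60$ found in [1] supplies exactly the missing $n^5$ term. In the periodic setting the drift $\kappa_\sigma$ is needed as well, since it displaces the wave by a distance of order one.

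Two questions remain open here. For resonant data, (a) gives a vanishing error only when $t=o(\epsilon^{-2})$. The proof also uses periodicity, through the lower bound on nonzero frequencies and the compactness of the isospectral tori, so it does not settle the corresponding problem on the line.
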